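\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\QQ{\mathbb{Q}}
\def\cQ{\mathcal{Q}}
\def\cN{\mathcal{N}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\Vol{\mathrm{Vol}}
\def\fs{\mathfrak{s}}
\def\one{\mathbf{1}}
\def\Ks{K^{\mathrm{s}}}
\def\Ko{K^{\mathrm{o}}}

\title[Cylinders of random square-tiled surfaces]
{Unicellular maps and the cylinders of random square-tiled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study random square-tiled surfaces in strata of quadratic differentials of
large genus $g$. Delecroix, Goujard, Zograf and Zorich found the law of their
number of horizontal cylinders when all singularities are simple zeros. We
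determine this law in every stratum with at most $g^{1/2+\varepsilon}$ poles,
uniformly in the orders of the zeros. We also describe the heights of the
cylinders and the way they cut the surface. The answer depends only on the
dimension $E$ of the stratum and on its number $p$ of poles. A transition occurs
when $p$ has order $\sqrt g$: separating cylinders appear, and their number is
asymptotically Poisson with mean $p^2/4E$.

The proof reveals all the faces of the critical graph but one. What remains is a
unicellular map with unknown degrees, which we count with the C-decorated trees
of Chapuy, F\'eray and Fusy.
\end{abstract}
\maketitle

\section{Introduction}

A square-tiled surface is a surface glued from unit squares by translations and
half-turns. These surfaces are the integer points of the moduli spaces of
quadratic differentials. They are related to Masur--Veech volumes, to meanders
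and to simple closed geodesics (see \cite{DGZZ21} and the references there).
Each of them decomposes into horizontal cylinders, much as a permutation
decomposes into cycles, and one would like to know what this decomposition looks
like when the genus is large and the cone angles, that is the \emph{stratum},
are prescribed. The known results are of two kinds.

The first kind consists of exact formulas. For the principal strata, where all
zeros are simple, the contribution of each type of decomposition is expressed in
\cite{DGZZ21} by intersection numbers. Duryev, Goujard and Yakovlev \cite{DGY}
gave a formula of this nature for strata with odd orders, and Yakovlev
\cite{Yak} counted cylinders in the minimal strata of Abelian differentials.

The second kind is asymptotic. Aggarwal \cite{Agg} estimated the intersection
numbers and the volumes of the principal strata. Building on his work,
Delecroix, Goujard, Zograf and Zorich \cite{DGZZ22} described a random surface
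with simple zeros and no poles: it has about $\frac12\log g$ cylinders, with an
explicit local law, and their core curves do not separate it. The other strata
are not reached by this method. The Abelian ones are the subject of a conjecture
in \cite{DGZZ22}, and conjectures on random surfaces in quadratic strata are
formulated in \cite{DGY}.

In this paper we solve the problem for all strata of quadratic differentials
with at most $g^{1/2+\varepsilon}$ poles. The results are stated in
Section~\ref{SectMain}. With $o(\sqrt g)$ poles, the picture of \cite{DGZZ22}
turns out to be universal. From $\sqrt g$ poles on, it is superposed with an
independent Poisson family of separating cylinders. To our knowledge this second
phenomenon is new even in the principal strata.

Our starting point is the bijection of Chapuy, F\'eray and Fusy \cite{CFF}, by
which each vertex of a unicellular map is made of an odd number of vertices of a
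plane tree. In Section~\ref{SectTrees} we deduce from it that the probability
for a random gluing to have one face hardly depends on the vertex degrees,
except for vertices of degree one, which start to matter when there are about
$\sqrt g$ of them. We may therefore reveal the faces bounding the cylinders one
after the other, with almost no control on what is left, and count the last face
with trees. This is done in Section~\ref{SectFew}, after two general estimates
in Section~\ref{SectTools} and a bound for surfaces with many cylinders in
Section~\ref{SectMany}. We use neither intersection numbers nor characters.

Several ingredients have antecedents. C-decorated trees were first applied to
square-tiled surfaces in \cite{Yak}. The faces of a random gluing were compared
to the cycles of a random permutation in \cite{Gam,CP}, and were explored edge
by edge in \cite{BCP}. Lemma~\ref{LemQuasi} is a variant of the entropy
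inequalities used for random regular graphs, see \cite{BS}.

\section{The main result}\label{SectMain}

\subsection{Square-tiled surfaces and their cylinders}
Our surfaces are closed, connected and oriented, and their horizontal direction
cannot be oriented consistently. The \emph{singularities} are the vertices of
angle different from $2\pi$, and they are labelled from $1$ to $n$. A surface of
genus $g$ lies in the stratum $\cQ(d_1,\dots,d_n)$ if its $i$-th singularity has
angle $\mu_i\pi$, where $\mu_i=d_i+2\in\{1,3,4,\dots\}$. The singularities with
$\mu_i=1$ are the \emph{poles}, and we let $p$ be their number. We set
\[E=2g-2+n,\qquad M=2E=\sum_i\mu_i,\qquad \lambda=\frac{p^2}{4E}.\]
The number $E$ is the complex dimension of the stratum.

The horizontal segments issued from the singularities form the \emph{critical
graph}, which has $E$ edges. Its complement is a union of \emph{cylinders}, each
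with an integer circumference and an integer height. A \emph{slit} is an edge
joining two poles. A cylinder bounded by a slit is a \emph{slit cylinder}, and
its core curve cuts off a disk with two poles. The other cylinders are
\emph{ordinary}. We denote by $\Ks$ and $\Ko$ the numbers of cylinders of these
two kinds.

As in \cite{DGZZ21,DGY}, the volume of a family of surfaces in the stratum is
\[2E\lim_{N\to\infty}N^{-E}\,\#\{\text{surfaces of the family with at most $2N$
squares}\},\]
where a surface $S$ has weight $1/|\mathrm{Aut}\,S|$. For the whole stratum this
is the Masur--Veech volume. Probabilities for a \emph{random square-tiled
surface} are ratios of volumes.

In the whole paper we assume that
\[p\le g^{1/2+\varepsilon},\qquad \varepsilon=10^{-5}.\]
All asymptotic statements hold as $g\to\infty$, \emph{uniformly} over such
strata, and $c,C$ denote positive constants. We set $\kappa=E^{1/10000}$, so
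that $p\le E^{1/2}\kappa^{1/10}$ and $\lambda\le\kappa^{1/5}$.

\subsection{The law of the cylinders}

\begin{theo}\label{ThmMain}
A random square-tiled surface in $\cQ(d_1,\dots,d_n)$ has the following
properties.
\begin{enumerate}[label=(\roman*)]
\item For any fixed $t>0$, uniformly in $0\le k\le t\log E$,
\[\mathrm{Prob}(\Ko=k+1)=\frac{\sqrt\pi}{2\sqrt E}\,
\frac{(\frac12\log E)^k}{k!}
\left(\frac1{\Gamma(1+k/\log E)}+o(1)\right).\]
\item Up to an error $o(1)$ in total variation, $\Ks$ is a Poisson variable of
mean $\lambda$, independent of $\Ko$.
\item With probability $1-o(1)$, the critical graph is made of its slits and of
a single other component.
\item For any fixed $q\ge1$, all cylinders have height at most $q$ with
probability
\[\sqrt{\frac q{q+1}}\;e^{-\lambda/(2q+1)}+o(1).\]
\end{enumerate}
\end{theo}

Without poles, $\Ko$ is the total number of cylinders. For $\cQ(1^{4g-4})$ we
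then recover the laws found in \cite{DGZZ22}.

Theorem~\ref{ThmMain} follows from a more precise estimate. Fix
$q\in\{1,2,\dots,\infty\}$, and let $\Vol^q_{j,k}$ be the volume of the surfaces
with $\Ks=j$, $\Ko=k$ and all heights at most $q$. Write
$(p)_{i}=p(p-1)\cdots(p-i+1)$ and
\[\psi(\ell)=\frac{(1-e^{-\ell})(1-e^{-q\ell})}{\ell},\qquad
\beta=1-\frac1{2q+1},\qquad
I_k(x)=\frac1{2^kk!}\int\prod_{i=1}^k\psi(\ell_i)\,d\ell_i,\]
where the integral is over $\ell_i>0$ with $\ell_1+\dots+\ell_k\le x$.

\begin{theo}\label{ThmPrecise}
Let $\Pi=\prod_i2^{\mu_i}/\mu_i$. Uniformly for $k\ge1$ and $j+k\le\kappa$,
\[\Vol^q_{j,k}=(1+o(1))\,\frac{2\,\Pi}{\sqrt{\pi E}}\cdot
\frac{e^{-\lambda}(p)_{2j}\,\beta^j}{(4E)^j\,j!}\cdot I_{k-1}(E).\]
The same estimate holds if one counts only the surfaces described in
Theorem~\ref{ThmMain}(iii). The other values of $(j,k)$ contribute
$O(e^{-\kappa}\Pi)$ in total.
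\end{theo}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
We have $p^{2j}(1-2j^2/p)\le(p)_{2j}\le p^{2j}$. So the sequence
$e^{-\lambda}(p)_{2j}/((4E)^jj!)$ is at $\ell^1$-distance $O(p/E+p^3/E^2)=o(1)$
from the Poisson law of mean $\lambda$. Next, the Laplace--Stieltjes transform
of $\sum_ku^kI_k(x)$ is
\[\exp\Big(\frac u2\int_0^\infty e^{-s\ell}\psi(\ell)\,d\ell\Big)
=\left(\frac{(s+1)(s+q)}{s(s+q+1)}\right)^{u/2}.\]
By Karamata's theorem, $\sum_kI_k(E)\sim2\sqrt{E/\pi}\,\sqrt{q/(q+1)}$. The
terms with $j$ or $k$ above $\kappa/2$ do not matter in these sums, since
$I_k(E)\le(1+\log E)^k/k!$. For $q=\infty$ we obtain the normalizing constant
\begin{equation}\label{EqVol}
\Vol\,\cQ(d_1,\dots,d_n)=(1+o(1))\,\tfrac4\pi\,\Pi,
\end{equation}
and (ii), (iii) and (iv) follow.

For $q=\infty$ the transform is $(1+1/s)^{u/2}$. Hence
\[\sum_ku^kI_k(E)={}_1F_1(-u/2;1;-E)
=E^{u/2}\Big(\frac1{\Gamma(1+u/2)}+O(1/E)\Big),\]
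uniformly for $u$ in compact subsets of $\mathbb C$, by the classical expansion
of Kummer's function. The standard extraction of the coefficient of $u^k$ on the
circle $|u|=2k/\log E$ (see \cite{Hw}) gives (i).
\end{proof}

\begin{remark}
Formula \eqref{EqVol} is the one predicted in \cite{ADGZZ} for at most $\log g$
poles, and proved in \cite{Agg} for principal strata. For volumes with many
poles, see \cite{RZ}.
\end{remark}

\begin{remark}
By \cite{DGZZ21}, the cylinders of a random surface in
$\cQ(1^{4g-4+p},-1^p)$ have the same topological law as a random multicurve on a
surface of genus $g$ with $p$ cusps. In our range, the number of components of
this multicurve that cut off two cusps is thus asymptotically Poisson with mean
$p^2/24g$.
\end{remark}

\subsection{Reformulation in terms of maps}
Let $H$ be a set of $M$ \emph{half-edges}, and let $\sigma$ be a permutation of
$H$ whose cycles, the \emph{vertices}, have lengths $\mu_1,\dots,\mu_n$. A
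\emph{gluing} is a fixed-point-free involution $\alpha$ of $H$. Its cycles are
the \emph{edges}, and the cycles of $\varphi=\sigma\alpha$ are the \emph{faces}.
We also think of $h$ and $\alpha h$ as the two \emph{sides} of their edge. A
\emph{stretch} is a set of consecutive sides of a face, possibly the whole face.
The number of faces has the parity of $E-n$, so it is even.

Give each edge a length $x_e>0$, and let $X=\sum_ex_e$. For $U\subset H$, let
$\ell(U)$ be the sum of the lengths of the sides in $U$. Under $\PP$, the gluing
is uniform and the lengths are independent exponential variables of mean $1$.

Let $P=\{\{f_i,f_i'\}\}_{i\le K}$ be a matching of all the faces, and let $B$ be
the integer matrix of the map $x\mapsto(\ell(f_i)-\ell(f'_i))_{i\le K}$. We call
$P$ \emph{admissible} if $B$ has rank $K$ and if gluing a cylinder on each pair
gives a connected surface. When $B$ has full rank, $\EE[G\,\delta(Bx)]$ denotes
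the average over $\alpha$ of $\int_{x>0}G\,e^{-X}\delta(Bx)\,dx$. Put
$\omega(\ell)=\ell(1-e^{-q\ell})/(1-e^{-\ell})$, which is at most $1+\ell$, and
\[S_{j,k}=2\,\EE\Big[\sum_P\prod_i\omega(\ell(f_i))\,\delta(Bx)\Big].\]
The sum is over admissible matchings with $j$ pairs containing the face of a
slit and $k$ other pairs.

\begin{lem}\label{LemReform}
We have $\Vol^q_{j,k}=2E\binom{2E}{E}S_{j,k}/\prod_i\mu_i$.
\end{lem}
\begin{proof}
Mark a horizontal direction at each singularity, in one of $\prod\mu_i$ ways. A
marked surface is given by a gluing, a matching, positive integer lengths with
$Bx=0$, and, for each cylinder, a height and one of $\ell(f_i)$ twists.

A vector in the kernel of $B^{\mathsf T}$ gives opposite values to the two faces
of each pair and to the two sides of each edge. On a connected surface, a
nonzero such vector exists if and only if the horizontal direction can be
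oriented. So our surfaces correspond to admissible matchings. For these, the
group $\mathbb Z^K/B\mathbb Z^E$ is generated by one basis vector, which is its
own opposite. It is not trivial since the columns of $B$ have even sums. The
integer points of $\ker B$ therefore have density $2$ for the measure
$\delta(Bx)dx$.

Now weight each surface by $e^{-t\cdot\mathrm{area}}$. A cylinder of
circumference $\ell$ contributes $t^{-1}\omega(t\ell)e^{-t\ell}$, and the
circumferences add up to $X$. As $t\to0$, Riemann sums show that $t^E$ times the
total weight tends to $(2E-1)!!\,S_{j,k}/\prod\mu_i$. We conclude with
Karamata's theorem.
\end{proof}

As a check, summing over all admissible matchings gives
$\Vol\,\cQ(-1^4)=2\pi^2$ and $\Vol\,\cQ(2,-1^2)=4\pi^2/3$, in agreement with
\cite{Gou}. Since $2E\binom{2E}E\sim2^M\cdot2\sqrt{E/\pi}$,
Theorem~\ref{ThmPrecise} reduces to Propositions~\ref{PropMany}
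and~\ref{PropFew} below.

\section{The last face and C-decorated trees}\label{SectTrees}

\subsection{Revealing a gluing edge by edge}
Suppose that some edges have been revealed. The remaining half-edges are
\emph{free}, and we write $m$ for their number. A face is \emph{closed} if all
its edges are revealed. For $h$ free, let $\tau(h)$ be the first free element of
the sequence $\sigma h,\varphi\sigma h,\varphi^2\sigma h,\dots$. The sides
skipped form the \emph{arc} of $h$. The cycles of $\tau$ are the \emph{holes},
and a hole is \emph{small} if it has size $1$ or $2$. Initially the holes are
the vertices. The faces that are not closed correspond to the cycles of
$\tau\alpha$ on the free half-edges.

A \emph{step} consists in selecting a free half-edge $h$ and revealing its
partner $\alpha h$, which is uniform among the $m-1$ others, together with the
length of the edge. There are two cases.
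\begin{itemize}
\item If $h$ and $\alpha h$ lie in distinct holes, of sizes $a$ and $b$, these
\emph{merge} into a hole of size $a+b-2$.
\item If they lie in the same hole, of size $a$, it \emph{splits} into two holes
of total size $a-2$.
\end{itemize}
In both cases a hole of size $0$ is a newly closed face. A step is \emph{lucky}
if it is a split and one of the two pieces has size at most $3$. At most $8$
partners make a step lucky. Hence, for any rule of selection and any $u\ge1$,
\begin{equation}\label{EqLucky}
\EE\big[u^{\#\text{lucky steps}}\big]\le
\prod_{m\le M\text{ even}}\Big(1+\frac{8u}{m-1}\Big)\le e^{Cu\log E}.
\end{equation}

The \emph{walk} from a free half-edge $h_0$, called the \emph{root}, performs
steps at $h=\tau(h_0)$ until the partner is $h_0$. This last step is the
\emph{closing step}. The walk follows a face, starting with the arc of $h_0$.
The hole containing $h_0$ is the \emph{current hole}. If $\alpha h_0$ lies in a
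face $f$ and $h_0$ in another face, the walk goes once around $f$. In this case
$h_0$ stays free, and the current hole has size at least $2$, up to the closing
step.

\subsection{The probability of a single face}
A \emph{C-decorated tree} is a rooted plane tree with a permutation of its
vertices whose cycles have odd lengths and carry a sign.

\begin{theo}[Chapuy, F\'eray and Fusy {\cite[Theorem 5]{CFF}}]\label{ThmCFF}
There is a bijection between $2^{b+1}$ copies of the set of rooted unicellular
maps with $b$ edges and the set of C-decorated trees with $b$ edges. The graph
of the map is obtained from the tree by merging the vertices of each cycle.
\end{theo}

\begin{prop}\label{PropOneFace}
Consider a partial gluing with $m$ free half-edges and an odd number of closed
faces. Assume that at most $m^{0.55}$ holes are small, and that $p'$ holes have
size $1$. As $m\to\infty$, a uniform completion has exactly one more face with
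probability
\[(1+o(1))\,\frac2m\,e^{-p'^2/2m}.\]
\end{prop}
\begin{proof}
Let $m=2b$ and let $\nu_1,\dots,\nu_v$ be the sizes of the holes. We must count
unicellular maps having the holes as vertices. The parity assumption means that
$v\equiv b+1$ modulo $2$.

There are $2\cdot b!$ rooted plane trees with $b+1$ labelled vertices of
prescribed degrees (this is classical, see \cite[Section 3.4]{CFF}). A cycle of
$o_i$ vertices of total degree $\nu_i$ can be given degrees in
$\binom{\nu_i-1}{o_i-1}$ ways, and has $o_i$ starting points. By
Theorem~\ref{ThmCFF}, the number of rooted unicellular maps with labelled
vertices of degrees $\nu_i$ is
\[2^{v-b-1}\cdot2\cdot b!\sum_{\substack{o_i\text{ odd}\\ \sum o_i=b+1}}
\prod_i\frac1{o_i}\binom{\nu_i-1}{o_i-1},\]
which is a form of the Goupil--Schaeffer formula \cite{GS}. To count gluings, we
multiply by $\prod\nu_i/2b$. After division by $(2b-1)!!$, the probability we
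are looking for becomes
\begin{equation}\label{EqOdd}
\frac{4^b}{2b\binom{2b}b}\;\PP(O_1+\dots+O_v=b+1),
\end{equation}
where the $O_i$ are independent binomial variables with parameters
$(\nu_i,\frac12)$, conditioned to be odd. The prefactor is equivalent to
$\sqrt{\pi/2m}$.

For small holes we have $O_i=1$. Let $m'$ be the total size of the other holes.
With $\zeta=-2p'/m'+i\theta$, Fourier inversion on the even integers gives
\[\PP\Big(\sum O_i=b+1\Big)=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{(p'/2-1)\zeta}
\prod_{\nu_i\ge3}\Big(\cosh^{\nu_i}\tfrac\zeta2-\big(-\sinh\tfrac\zeta2\big)^{\nu_i}\Big)
d\theta.\]
For $|\theta|\le m^{-0.4}$ the product is $\exp(m'\zeta^2/8+O(m|\zeta|^3))$, so
the integrand is $(1+o(1))\exp(-m'\theta^2/8-p'^2/2m')$. For the other values of
$\theta$, we bound each factor by
$(|\cosh\frac\zeta2|^3+|\sinh\frac\zeta2|^3)^{\nu_i/3}$. The integrand is then
$O(\exp(-cm\theta^2+Cp'^2/m))=O(\exp(-cm^{0.2}))$. Since
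$m-m'\le2m^{0.55}$, the integral with its factor $1/\pi$ is equivalent to
$\sqrt{8/\pi m}\,e^{-p'^2/2m}$.
\end{proof}

Formula \eqref{EqOdd} explains the threshold in Theorem~\ref{ThmMain}. A vertex
of degree $\nu\ge2$ gives on average $\nu/2$ vertices to the tree, whereas a
pole gives $1$ instead of $\frac12$. This bias competes with fluctuations of
order $\sqrt m$.

\section{Two general estimates}\label{SectTools}

\subsection{Relaxing linear constraints}
\begin{lem}\label{LemThick}
Let $B$ be an integer matrix with $K$ rows and rank $K$. Then
$\int\delta(Bx)e^{-X}dx\le1$, and for any function $G\ge0$,
\[\int G(x)\,\delta(Bx)e^{-X}dx\le e^K\int G^*(x)\,e^{-X}dx.\]
Here $G^*(x)$ is the supremum of $G(x')$ over all $x'$ such that $0<x'\le x$,
$Bx'=0$ and $\|x-x'\|_1\le K$.
\end{lem}
\begin{proof}
Choose $K$ columns with nonzero determinant. This determinant is an integer, so
$\delta(Bx')dx'$ is at most the Lebesgue measure in the other coordinates. This
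gives the first claim. For the second one, add a vector $z\in[0,1]^K$ to the
chosen coordinates. The map $(x',z)\mapsto x'+z$ is injective, preserves the
Lebesgue measure, and increases $X$ by at most $K$.
\end{proof}

\subsection{Faces are evenly mixed}
A set $U\subset H$ is \emph{simple} if there are at most two sides $h$ such that
exactly one of $h$, $\varphi h$ is in $U$. For instance, a union of faces and of
one stretch is simple, and so is its complement. We write
$\langle U,V\rangle=|U\cap\alpha V|$, and we let $p(U)$ be the number of poles
in $U$.

\begin{lem}\label{LemQuasi}
Let $C(\lambda+\log E)\le\Theta\le E$. With probability at least
$1-e^{-\Theta/2}$, all simple sets $U,V$ satisfy
\[\langle U,V\rangle=\bar e+O\big(\sqrt{\Theta\bar e}+\Theta\big),\qquad
p(U)=\bar p+O\big(\sqrt{\Theta\bar p}+\Theta\big),\]
where $\bar e=|U||V|/M$ and $\bar p=p|U|/M$.
\end{lem}
\begin{proof}
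Color $H$ with four colors according to membership in $U$ and $V$, and call
$\chi$ this coloring. The \emph{type} of $h$ is $(\chi(h),\chi(\sigma h))$.
Except on at most four edges, which we call defective, $\chi$ is constant along
faces, so that the types of $h$ and $\alpha h$ are reverse of each other. We
bound the expected number of colorings with this property and with given
statistics.

Among the $M'=M-p$ half-edges that are not poles, let $n_{ab}$ have type
$(a,b)$. Put $n_a=\sum_bn_{ab}=\sum_bn_{ba}$, $\bar n_{ab}=n_an_b/M'$ and
$D=\sum n_{ab}\log(n_{ab}/\bar n_{ab})$. Among the non-defective edges, let
$j_0$ be the number of slits, and let $p_a$ be the number of the other edges
that end at a pole of color $a$. Put $p_*=\sum p_a$.

\emph{Coloring the vertices.} Consider a vertex of degree $d\ge3$. The product
over its half-edges of $n_{\chi(h)}/M'$ is a probability law on its colorings.
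It remains one if we multiply it by $n_{ab}/\bar n_{ab}$ for the types $(a,b)$
of all half-edges but one, since it is then the law of a Markov chain. Take the
geometric mean of these $d$ Markov laws, each with weight $2/(3(d-1))$, and of
the product law with the remaining weight. This mean has total mass at most $1$,
and each ratio $n_{ab}/\bar n_{ab}$ appears in it with exponent $2/3$. So at
most $e^{-2D/3}\prod_a(M'/n_a)^{n_a}$ colorings of the non-poles have statistics
$(n_{ab})$.

\emph{Gluing.} Given such a coloring, choose the defective edges in $M^{O(1)}$
ways, and the colored slits in at most $(2p^2)^{j_0}/j_0!$ ways. Then color the
other poles, attach them to half-edges of types $(a,a)$, and match the rest. As
$(n)_i(n-i-1)!!\le\sqrt{n!}\,n^{i/2}$, this can be done in at most
\[\binom{p_*}{p_1,\dots,p_4}\prod_an_{aa}^{p_a/2}\prod_{a,b}\sqrt{n_{ab}!}\]
ways. We divide by $(M-1)!!\ge M^{-1/2}\sqrt{M'!}\,M'^{p/2}$ and use
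$\prod n_{ab}!/M'!\le M^{C}e^{D}\prod_a(n_a/M')^{2n_a}$. With
$r_a=\sqrt{n_{aa}/M'}$, the expected number of colorings is at most
\[M^Ce^{-D/6}\,\frac{(2p^2/M')^{j_0}}{j_0!}\,
\prod_a\Big(\frac{p_*r_a}{p_a}\Big)^{p_a}.\]

\emph{Conclusion.} We use twice the inequality
$x\log(x/y)-x+y\ge(\sqrt x-\sqrt y)^2$. It first gives
$\sum(\sqrt{n_{ab}}-\sqrt{\bar n_{ab}})^2\le D$, and in particular
$|r_a-n_a/M'|\le\sqrt{D/M'}$. It then bounds the last product by
$\exp(-D'+4p\sqrt{D/M'})$, where $D'=\sum_a(\sqrt{p_a}-\sqrt{p_*r_a})^2$. The
expectation is therefore at most $M^C\exp(C\lambda-D/12-D'-j_0)$. There are
$M^{O(1)}$ possible statistics. So, with the stated probability, $D$, $D'$ and
$j_0$ are $O(\Theta)$ for all colorings.

On this event $p_*r_a=pn_a/M'+O(\Theta)$, because $p^2/M\le\Theta$. This gives
the estimate of $p(U)$, and shows that $U$ contains
$|U|(1+O(p/M))+O(\Theta)$ non-poles. Finally, $\langle U,V\rangle$ is, up to
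$O(1)$, the sum of $p(U\cap V)$ and of the $n_{ab}$ with $a$ a color of $U$ and
$b$ a color of $V$. The terms $p(U\cap V)$ and $\bar e\,p/M$ are both
$O(\sqrt{\Theta\bar e}+\Theta)$, and the result follows.
\end{proof}

\section{Surfaces with many cylinders}\label{SectMany}

Let $S_K=\sum_{j+k=K}S_{j,k}$. In this section $\kappa<K\le E$, and we set
$\rho=(K/\log E)^{1/3}$.

\begin{prop}\label{PropMany}
We have $\sum_{K>\kappa}S_K\le e^{-2\kappa}$ for $g$ large enough.
\end{prop}

\subsection{Closing many faces}
The \emph{potential} $\Psi$ of a partial gluing is twice its number of closed
faces, plus its number of small holes other than free poles.

\begin{lem}\label{LemPotential}
If a partial gluing has potential $\Psi$ and at least $E/\log^3E$ free
half-edges, a uniform completion has $2K$ faces with probability at most
$e^{CK}\rho^{\Psi-4K}$.
\end{lem}
\begin{proof}
We complete the gluing in two phases, and stop as soon as $\Psi\ge4K$. This
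happens at some point if there are $2K$ faces. It is enough to show that the
expectation of $\rho^\Psi$ is multiplied by at most $e^{CK}$.

In the first phase, as long as a free pole remains, we glue it. If this turns a
hole of size $3$ into a hole of size $2$, we glue at once a half-edge of this
hole. Such a move raises $\Psi$ in three cases only:
\begin{itemize}
\item a partner is a free pole (probability $O(p/m)$, increase at most $2$);
\item the pole meets another hole of size $1$ (probability $O(K/m)$, increase
$1$);
\item the hole of size $2$ is glued to itself (probability $O(1/m)$, increase
$4$).
\end{itemize}
There are at most $p$ moves, so this phase costs a factor
\[\exp\big(Cp\,(p\rho^2+K\rho+\rho^4)\log^3E/E\big)\le e^{CK}.\]

In the second phase there is no free pole, and we proceed in any order. A merge
never raises $\Psi$. A split raises it only if it is lucky, and by at most $3$.
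We conclude with \eqref{EqLucky} for $u=\rho^3$.
\end{proof}

\subsection{Proof of Proposition~\ref{PropMany}}
By Lemma~\ref{LemThick},
\begin{equation}\label{EqSK}
S_K\le C^K\,\EE\sum_P\prod_{i=1}^K
\big(1+\min(\ell(f_i),\ell(f'_i))\big)\,e^{-|\ell(f_i)-\ell(f'_i)|},
\end{equation}
where $P$ now runs over all matchings with $K$ pairs. There are at most $(2K)^K$
of them, and the product is at most $(1+X/K)^K$. As $X$ is independent of
$\alpha$, Lemma~\ref{LemPotential} gives $S_K\le(CE)^K\rho^{-4K}$. This is at
most $E^{-K/20}$ if $K\ge E^{0.8}$.

Assume now that $K<E^{0.8}$, and let $\Theta=C_1K\log E$ with $C_1$ large. By
the Cauchy--Schwarz inequality, an event of probability $e^{-c\Theta}$
contributes at most $E^{-K}$ to \eqref{EqSK}. We may thus assume that the
conclusion of Lemma~\ref{LemQuasi} holds. By Chernoff's bound, we may also
assume that $\ell(U)\le2|U|+\Theta$ for each of the $4^K$ unions of faces $U$.
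In particular $X\le3E$.

Let $W$ be the union of the $\lceil K/\log E\rceil$ faces with most sides. Then
$|W|\ge E/\log E$, so $\langle W,W\rangle\ge E/\log^3E$. A face $f$ outside $W$
is \emph{rich} if $\langle f,W\rangle\ge(1+\ell(f))/\log^2E$. Let $U$ be the
union of the faces outside $W$ that are not rich and have length at least
$\log^4E$. We have
\[\frac{|U|}{4\log E}-C\Theta\le\langle U,W\rangle\le
\frac{4|U|+2\Theta}{\log^2E}.\]
So $\ell(U)=O(K\log^2E)$, and $U$ contains $O(K/\log^2E)$ faces.

Call a pair \emph{rich} if both its faces are. The other pairs contribute at
most $(\log E)^{CK}$ to the product in \eqref{EqSK}. Indeed, $O(K/\log E)$ of
them meet $U\cup W$, and each remaining one has a face shorter than $\log^4E$.

Suppose that there are $K_1$ rich pairs. The other faces can be matched in at
most $(2K)^{K-K_1}$ ways. Order the rich pairs and their faces. For each of
these faces $f$, choose a root $h_0\in W$ with $\alpha h_0\in f$, in one of
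$\langle f,W\rangle$ ways. After division by the numbers of roots, the weight of
a rich pair is at most $(\log E)^4\,w_i$, where
\[w_i=\frac{e^{-|\ell(f_i)-\ell(f'_i)|}}{1+\ell(f_i)}\,\one_{\ell(f_i)\le6E}.\]

Fix the $2K_1$ roots and perform the walks from them in order. Edges with both
sides in $W$ are not revealed, so at least $E/\log^3E$ half-edges stay free. Let
$\Lambda$ be the number of lucky steps that are not closing steps. Each of them
closes one face or leaves one hole behind. A closing step closes the face being
walked, and either leaves one hole behind or closes a face of $W$. After the
walks we therefore have
\[\Psi\le2\Lambda+6K_1+\lceil K/\log E\rceil.\]
On the event that the walks behave in this way, we claim that
\begin{equation}\label{EqWalks}
\EE\Big[\rho^{2\Lambda}\prod_{i\le K_1}w_i\Big]\le
e^{CK}\big(C\log^7E/E^2\big)^{K_1}.
\end{equation}
If we divide the weight of each non-closing step by $1+8\rho^2/(m-1)$, the
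choice of its partner becomes a sub-probability. As in \eqref{EqLucky}, this
costs $e^{CK}$ in total. Next, a step starting at distance $a$ from the root,
along an edge of length $x$, is closing with probability at most $\log^3E/E$.
For any $G\ge0$ we have $\EE\,G(a+x)=\EE\int_a^{a+x}G$, and the intervals
$(a,a+x)$ of the successive steps of a walk are disjoint. So a walk with weight
$G(\ell(f))$ contributes at most $(\log^3E/E)\int G$. Integrating over
$\ell(f'_i)$ and then over $\ell(f_i)$, from the last pair to the first, gives
\eqref{EqWalks}.

We sum over the $M^{2K_1}$ choices of roots and apply Lemma~\ref{LemPotential}
after the walks. Since $1/K_1!\le e^KK^{-K_1}$, we obtain
\[S_K\le E^{-K}+(\log E)^{CK}\sum_{K_1\le K}K^{K-2K_1}\rho^{6K_1-4K}
\le(\log E)^{C'K}K^{-K/3}.\]
As $K>\kappa$, the proposition follows.\qed

\section{Surfaces with few cylinders}\label{SectFew}

In this section $j+k\le\kappa$, and we set
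\[w=\kappa^8,\qquad L=\kappa^{24}.\]
A quantity is \emph{negligible} if it is $O(\exp(-\kappa^{3/2}))$.

\begin{prop}\label{PropFew}
The term $S_{j,0}$ is negligible. For $k\ge1$,
\[S_{j,k}=(1+o(1))\,\frac{e^{-\lambda}(p)_{2j}\,\beta^j}{(4E)^j\,j!}\cdot
\frac{I_{k-1}(E)}E,\]
and this remains true if one counts only the gluings that are connected apart
from their slits.
\end{prop}

Both sides vanish if $2j>p$. Otherwise the right-hand side is at least
$E^{-C\kappa}$, so negligible terms can be ignored. We write $\sim$ for equality
up to a factor $1+o(1)$ and a negligible term.

\subsection{Good configurations}
We say that $(\alpha,x)$ is \emph{good} if the conclusion of
Lemma~\ref{LemQuasi} holds with $\Theta=\kappa^2$, and if
\[\big|\ell(U)-|U|\big|\le\kappa\sqrt{|U|}+\kappa^2\]
whenever $U$ is $H$, a stretch, or a set $f\cap\alpha f'$ with $f,f'$ two faces.
By Bernstein's inequality this fails with probability $e^{-c\kappa^2}$, even if
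the right-hand side is halved.

By Lemma~\ref{LemThick}, bad configurations also have mass $e^{-c\kappa^2}$
under any system of at most $\kappa$ independent integer constraints. All the
weights and numbers of labellings that we use are at most $(E+X)^{C\kappa}$.
Hence \emph{bad configurations contribute negligibly to all the expressions
below}.

A pair of faces is \emph{short} if its length is at most $L$, and \emph{long}
otherwise. In a good configuration we have $X=E+O(\kappa\sqrt E)$, the pairs
containing a slit are short, and short faces have at most $2L$ sides. Since the
lengths of the pairs add up to $X$, there is a long pair. So $S_{j,0}$ is
negligible.

For $k\ge1$, we mark one pair, chosen with probability $\ell(f_i)/X$. We discard
the case where it is shorter than $E/\kappa^2$, which makes a relative error
$O(1/\kappa)$. Let $s$ be the number of ordinary short pairs, and let $r=k-1-s$.
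We order the $j$ slit pairs, the $s$ ordinary short pairs, the $r$ unmarked long
pairs, and the two faces of each ordinary pair. The long faces are then denoted
by $F_1,\dots,F_{2r+2}$, where $F_{2i-1}$ is matched with $F_{2i}$ and the
marked pair comes last. We call $W=F_{2r+2}$ the \emph{last face}. By
Lemma~\ref{LemQuasi}, in a good configuration every long face, including $W$,
has a side whose opposite lies in $W$.

\subsection{Short cylinders}
A \emph{seed} $\fs$ consists of the labelled short faces, with their edges and
the lengths of these edges. We require that the short faces have at most $2L$
sides, that their constraints are independent, and that only the $j$ prescribed
ones are slits. We give seeds the measure $d\fs$ induced by $\PP$, multiplied by
$\omega(\ell(f))\one_{\ell(f)\le L}\,\delta(\ell(f)-\ell(f'))$ for each short
pair. Given the seed, the rest of the configuration is uniform, with law
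$\PP_\fs$.

An edge is \emph{double} if it is not a slit and has both sides in short faces.
A seed is \emph{generic} if it has no double edge and closes no other face. In a
good configuration with a generic seed, every face that is not a slit is linked
to $W$ by one or two edges. The gluing is then connected apart from its slits.
The matching is admissible, since some edge has both sides in $W$.

We have $\omega(\ell)=\ell(1+O(e^{-L}))$ for $\ell>L$. So, up to $\sim$, the
number $S_{j,k}$ is bounded from above by
\begin{equation}\label{EqSplit}
\sum_{s+r=k-1}\frac1{2^{k-1}j!\,s!\,r!\,E}\int d\fs\;\EE_\fs
\Big[\one_{\rm good}\sum_{(F_a)}\ell(W)^2\prod_{i\le r}\ell(F_{2i})
\prod_{i\le r+1}\delta\big(\ell(F_{2i-1})-\ell(F_{2i})\big)\Big].
\end{equation}
The same expression restricted to generic seeds is a lower bound, even for the
gluings that are connected apart from their slits.

\begin{lem}\label{LemSeeds}
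Let $A=\int_0^L\psi$. The set of all seeds and the set of generic seeds both
have mass $(1+o(1))\,(p)_{2j}(4E)^{-j}\beta^jA^s$.
\end{lem}
\begin{proof}
The ordered slits can be chosen in $(p)_{2j}/2^j$ ways. For each other short
face, choose its number $a$ of sides and a first side, and divide by $a$. These
faces have $T\le4\kappa^{25}$ sides in total. Choose which $u$ pairs of sides
form double edges. There are then $T-u+j$ edges, which are all present with
probability $(1+o(1))M^{-(T-u+j)}$.

The $T$ corners of these faces impose relations $h'=\sigma h$ between $2(T-u)$
half-edges. These relations form $T-2u$ paths and some cycles. A path can be
placed in at most $M$ ways. A cycle is a whole vertex, and all its edges are
double. If $v_1$ cycles are poles and $v$ are not, then $v_1\le u$ and
$v_1+3v\le2u$. Apart from the factor $(1+o(1))(p)_{2j}(4E)^{-j}$ coming from the
slits, the expected number of occurrences is thus at most
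\[M^{-u}p^{v_1}M^v\le(\kappa M^{-1/6})^u.\]
When $u=0$, we can choose the $T$ corners away from the poles, and at distance
at least $3$ from each other around the vertices, in at least
$(M-p-5T)^T=(1-o(1))M^T$ ways. No other corner then has both its half-edges
revealed, so the seed is generic.

We now integrate over lengths. The length of a face with $a$ distinct edges has
density $\gamma_a(\ell)=\ell^{a-1}e^{-\ell}/(a-1)!$, and
$\sum_a\gamma_a(\ell)/a=(1-e^{-\ell})/\ell$. The length of a slit face has
density $\frac12e^{-\ell/2}$. Up to errors $O(e^{-cL})$, a pair without double
edges therefore contributes
\[\int_0^L\Big(\frac{1-e^{-\ell}}\ell\Big)^2\omega(\ell)\,d\ell=A
\qquad\text{or}\qquad
\int_0^\infty\tfrac12e^{-\ell/2}\,\frac{1-e^{-\ell}}\ell\,\omega(\ell)\,d\ell
=\beta,\]
depending on its kind. This proves the lower bound.

If $t$ given pairs contain double edges, then $u\ge t/2$. The integral over
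their lengths is at most $(1+L)^t$, by Lemma~\ref{LemThick}. Their total
contribution is at most
\[(1+L)^t(2L)^{2t}\sum_{u\ge t/2}\big(16\kappa^{51}M^{-1/6}\big)^u
\le\kappa^{-2t}\qquad(t\ge1).\]
So the upper bound holds with $A+\kappa^{-2}$ and $\beta+\kappa^{-2}$ in place
of $A$ and $\beta$. This makes no difference, because $j,s\le\kappa$.
\end{proof}

\subsection{Smoothing the long constraints}
Let $\ell_0$ be the total length of the short pairs, each pair being counted
once. For $y=(y_1,\dots,y_r)$ with all $y_i>L$, define the \emph{targets}
\[z_{2i-1}=z_{2i}=y_i\quad(i\le r),\qquad
z_{2r+1}=z_{2r+2}=X-\ell_0-\sum_iy_i.\]
Let $\cD$ be the event that $X\le2E$ and $z_{2r+2}\ge E/\kappa^2$. Let $\cN$ be
the number of labellings $(F_a)$ of the remaining faces such that
$z_a\le\ell(F_a)\le z_a+w$ for all $a\le2r+1$.

\begin{lem}\label{LemSmooth}
Up to $\sim$, the expectation in \eqref{EqSplit} can be replaced by
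\[\frac1{2w^{2r+1}}\int\frac{dy}{y_1\cdots y_r}\;
\EE_\fs\Big[\one_{\rm good}\one_\cD\;\cN\prod_{a\le2r+2}z_a\Big].\]
\end{lem}
\begin{proof}
The lengths of all faces add up to $2X$. So the product of Dirac masses in
\eqref{EqSplit} equals $\frac12\int dy\prod_{a\le2r+1}\delta(\ell(F_a)-z_a)$,
and the weight in front of it is $\prod z_a/\prod y_i$. We must replace each
Dirac mass by the uniform law on $[z_a,z_a+w]$.

Fix $y$, $\alpha$ and the labelling. For $1\le a\le2r+1$, let $\cE_a$ be the set
of edges between $F_a$ and $W$. Let $\cE_0$ be the set of edges with both sides
in $W$. Write $n_a=|\cE_a|$, and let $\Sigma_a$ be the total length of $\cE_a$.
Fix the lengths of all other edges, the proportions of the lengths inside each
$\cE_a$, and $X$. The remaining coordinates are $\Sigma_1,\dots,\Sigma_{2r+1}$.
They differ from the $\ell(F_a)$ by constants, and their density is proportional
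to $\prod_{a\ge0}\Sigma_a^{n_a-1}$, where $\sum_{a\ge0}\Sigma_a$ is fixed.

It is enough to consider the boxes $\prod[z_a,z_a+w]$ that contain a good point.
For such a box, Lemma~\ref{LemQuasi} gives $n_a\ge c\kappa^{22}$, and we have
$\Sigma_a=n_a(1+O(\kappa^{-10}))$ on the whole box. The logarithmic derivatives
of the density are
\[\frac{n_a-1}{\Sigma_a}-\frac{n_0-1}{\Sigma_0}=O(\kappa^{-10}).\]
So the density is constant on the box up to a factor
$1+O(\kappa\cdot w\cdot\kappa^{-10})=1+o(1)$.
\end{proof}

\subsection{A guided exploration of the long faces}
A seed that closes an additional face does not contribute to \eqref{EqSplit},
because each long face has an edge outside the seed. For the other seeds we have
the following estimate.

\begin{lem}\label{LemGuided}
Up to an error that is negligible after integration over $\fs$ and $y$,
\[\EE_\fs\Big[\one_{\rm good}\one_\cD\;\cN\prod_{a\le2r+2}z_a\Big]
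=(1+o(1))\,2e^{-\lambda}w^{2r+1}\,\PP_\fs(\cD).\]
\end{lem}
\begin{proof}
We build a probability law $\QQ$ under which the faces have the target lengths,
and we compute its density.

\medskip\noindent\emph{The exploration.}
Draw in advance the sequence of lengths that will be given to the edges, in the
order in which they are revealed. This determines $X$ and the targets, and we
assume that $\cD$ holds. Put
\[R_a=z_{a+1}+\dots+z_{2r+2},\qquad
J_a^\pm=\big\lfloor(1\pm C_2\kappa^{-2})\,wR_a/M\big\rfloor,\]
with $C_2$ a large constant. Note that $R_a/M\ge\kappa^{-2}/2$, so that
$J_a^\pm\ge c\kappa^6$. We fix a sign and write $J_a=J_a^\pm$.

For $a=1,\dots,2r+1$, choose a uniform free root $h_0$ and a uniform index
$\iota\le J_a$, and walk from $h_0$. A step is \emph{late} if its edge ends at
distance at least $z_a$ from the root. At the $\iota$-th late step, take $h_0$
as partner, which closes a face $F_a$. At any other step, made at
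$h=\tau(h_0)$, take a uniform partner outside
$\{h_0,\tau(h),\tau^{-1}(h_0)\}$. After the last walk, complete the gluing
uniformly, conditionally on having exactly one more face.

We declare a \emph{failure}, and complete the gluing uniformly, in the following
cases:
\begin{enumerate}[label=(F\arabic*)]
\item more than $\kappa^2$ steps have been lucky;
\item $m$ falls below $E/\kappa^5$, or after the last walk the number $p'$ of
holes of size $1$ satisfies $|p'^2/2m-\lambda|>1/\kappa$;
\item a root lies in a hole of size $1$, or the current hole has size $2$ at a
step that is closing or that merges it with a hole of size $1$.
\end{enumerate}
Until a failure, the current hole has size at least $2$, each closing step
closes exactly one face, and the other steps close none. Small holes other than
free poles come from the seed or are left behind by lucky steps, so there are
$O(\kappa^{25})$ of them in total. In particular Proposition~\ref{PropOneFace}
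applies after the last walk.

Call a step \emph{narrow} if the current hole has size at most $3$. A merge with
a hole that is not small increases the size of the current hole. Hence a narrow
step is one of the first two steps of a walk, or comes at most two steps after a
lucky step or a merge with a small hole. There are thus
$O(p+\kappa^{25})\le E^{0.51}$ narrow steps. At any other step, exactly three
partners are excluded.

\medskip\noindent\emph{The density.}
Let $m_a$ be the value of $m$ after the $a$-th walk, with $m_0\sim M$ its
initial value, and put $m_*=m_{2r+1}$. We compare $\QQ$ with the measure under
which the roots are summed over and the partners follow $\PP_\fs$. Consider a
successful run.
\begin{itemize}
\item The choices of $h_0$ and $\iota$, and the closing step, give a factor
$(m_a+1)/(m_{a-1}J_a)$ for the $a$-th walk.
\item Each other step gives $(m-1)/(m-4)$, up to $1+O(1/m)$ if it is narrow. The
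product of these factors is $(1+o(1))(m_0/m_*)^{3/2}$.
\item By Proposition~\ref{PropOneFace}, the completion gives
$(1+o(1))\,e^\lambda m_*/2$.
\end{itemize}
The density of a successful run is therefore
\begin{equation}\label{EqDensity}
(1+o(1))\,\frac{e^\lambda}2\,\sqrt{Mm_*}\,\prod_{a\le2r+1}\frac1{J_a}.
\end{equation}
The same factors show that any run has density at most $E^{C\kappa}$. So bad
configurations are negligible under $\QQ$. By \eqref{EqLucky}, so is (F1), under
both measures.

\medskip\noindent\emph{Lengths in a good configuration.}
At a given time, let $V$ be the set of sides that are in short faces or have
been walked along. This is a simple set, and $m=\langle V^c,V^c\rangle$. Suppose
that $\ell(F_b)\in[z_b,z_b+2w]$ for all $b<a$, and that the $a$-th walk has
reached the end of a side at distance $z_a+u$, with $0\le u\le3w$. Let $Z$ be
the stretch of its sides that end at distance at least $z_a$. Then
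\[|Z|=u+O(\kappa\sqrt w),\qquad|V^c|=R_a+O(\kappa^2\sqrt E).\]
A side gives rise to a step exactly when its opposite has not been met before.
So the number of late steps made so far lies between $\langle Z,V^c\rangle$ and
$\langle Z,V^c\cup Z\rangle$. By Lemma~\ref{LemQuasi}, it equals
\[\big(u+O(w\kappa^{-2})\big)R_a/M.\]
Recall that each side has length $O(\kappa^2)$. For $C_2$ large, we obtain by
induction on $a$ the three following facts.
\begin{itemize}
\item A walk stays within distance $z_a+2w$ until its $J_a^+$-th late step.
\item If it closes within $J_a^-$ late steps, then $\ell(F_a)\le z_a+w$.
\item If $z_a\le\ell(F_a)\le z_a+w$, it closes within $J_a^+$ late steps.
\end{itemize}
In particular $|V^c|\ge E/2\kappa^2$ at all times, and so $m\ge cE/\kappa^4$. At
the end we have $p'=p(V^c)+O(\kappa^{25})$, and Lemma~\ref{LemQuasi} gives
\[m_*=(1+o(1))\,z_{2r+2}^2/M,\qquad p'^2/2m_*=\lambda+O(E^{-1/5}).\]
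Thus (F2) never occurs in a good configuration.

\medskip\noindent\emph{Failure (F3) is rare.}
Under $\QQ$, given the past, a root or a non-closing step picks a small hole or
is lucky with probability at most $\eta=E^{-0.49}$. So some root lies in a hole
of size $1$ with probability $O(\kappa\eta)$.

A step at which the current hole has size $2$ is the first of its walk, or
follows a lucky step, or follows a narrow step that merges with a small hole.
The expected number of such steps is $O(\kappa^2+\eta E^{0.51})$. One of them
merges with a hole of size $1$ with probability $O(\eta E^{0.02})$.

Finally, suppose that the current hole has size $2$ at a closing step. Then
either $\iota=1$, or the previous late step was lucky or picked a small hole.
This has probability at most $1/J_a+\eta$ for the $a$-th walk. Altogether (F3)
has probability $o(1)$.

\medskip\noindent\emph{Counting roots.}
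Take a good configuration with a labelling counted by $\cN$. Choose for each
$a\le2r+1$ a root $h_0$ in a face $F_b$ with $b>a$, such that
$\alpha h_0\in F_a$. By Lemma~\ref{LemQuasi}, the number of possible sequences
of roots is
\begin{equation}\label{EqRoots}
\prod_{a\le2r+1}\big(1+O(\kappa^{-2})\big)\,z_aR_a/M.
\end{equation}
In the corresponding walks, $h_0$ never becomes the next side to be walked. No
later face is closed, since each has a side opposite to $W$. So the excluded
partners are avoided and (F3) does not occur. Unless (F1) occurs, we get a
successful run for the sign $+$. Conversely, every successful run for the sign
$-$ that ends in a good configuration arises in this way.

The product of \eqref{EqDensity} and \eqref{EqRoots} is
\[(1+o(1))\,\frac{e^\lambda}{2w^{2r+1}}\prod_{a\le2r+2}z_a.\]
The runs for the sign $+$ have total probability at most $1$, which gives the
upper bound. The successful good runs for the sign $-$ have total probability
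$1-o(1)$, up to a negligible term, which gives the lower bound.
\end{proof}

\subsection{Final computation}
Uniformly in the seed and up to a negligible error, $\PP_\fs(\cD)$ lies between
the indicators of $\sum y_i\le E(1-C\kappa^{-2})$ and of
$\sum y_i\le E(1+C\kappa^{-2})$. We insert Lemmas~\ref{LemSeeds},
\ref{LemSmooth} and~\ref{LemGuided} in \eqref{EqSplit}. Up to $\sim$, the number
$S_{j,k}$ then lies between two values of
\[\frac{e^{-\lambda}(p)_{2j}\,\beta^j}{(4E)^j\,j!}\cdot\frac1E
\sum_{s+r=k-1}\frac{A^s}{2^{k-1}s!\,r!}
\int_{\substack{y_i>L\\ \sum y_i\le E'}}\frac{dy}{y_1\cdots y_r},\]
both with $E'=E(1+O(\kappa^{-2}))$.

In the definition of $I_{k-1}$, separate the variables below and above $L$. This
shows that the last sum lies between $I_{k-1}(E')$ and $I_{k-1}(E'+\kappa L)$,
up to a factor $1+o(1)$. For $t\ge1$ we have $\psi(t\ell)\le t\psi(\ell)$, and
hence $I_{k-1}(tx)\le t^{2k}I_{k-1}(x)$. As $k\le\kappa$, both bounds are
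$(1+o(1))I_{k-1}(E)$. This proves Proposition~\ref{PropFew}, and with it
Theorems~\ref{ThmPrecise} and~\ref{ThmMain}.\qed

\section{Conclusion}

We made no attempt to optimize $\varepsilon$. What matters is that the range
$p\le g^{1/2+\varepsilon}$ contains the whole transition. Our proof needs the
number of cylinders to be a small power of $g$, and says nothing when $p$ is
proportional to $g$. Slits that are replaced by trees with three poles should
become visible around $p=g^{2/3}$, where the cubic term in the expansion of
\eqref{EqOdd} stops being negligible. We have not proved this.

\end{document}
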